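\documentclass[12pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{indentfirst}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bnu}{\overline{\nu}}
\newcommand{\bsi}{\overline{\sigma}}

\title{The noncommutative Schur theorem\\ without amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

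\begin{document}
\maketitle

\begin{abstract}
We show that every finite coloring of the free semigroup on two letters, and hence of the free group, contains a monochromatic set $\{x,y,xy,yx\}$ with $xy\ne yx$. More generally, a group has this property if and only if none of its subgroups of finite index has a finite commutator subgroup. This removes amenability from the noncommutative Schur theorem of Bergelson and McCutcheon. Sufficiency is obtained by measuring the color classes along a random walk, and it rests on a recurrence theorem for commuting actions that have a stationary measure but possibly no invariant one. Necessity is shown by an explicit coloring.
\end{abstract}

\section*{Introduction}

A pattern is partition regular on a semigroup if, however the semigroup is split into finitely many pieces, one piece contains an instance of it. The classic example is due to I.~Schur \cite{S16}, who showed in 1916 that $\{x,y,x+y\}$ is partition regular on $\N$. The same holds for $\{x,y,xy\}$ in every infinite group, but this says nothing about noncommutativity, since $x$ and $y$ may well commute. The noncommutative form of the question asks for both products:
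$$\{x,\ y,\ xy,\ yx\},\qquad xy\ne yx.$$
Some hypothesis on the group is needed. For instance, if there is an abelian normal subgroup of finite index, then coloring by its cosets rules the pattern out.

The first general positive result appeared in 1998. Building on the Roth theorem for amenable groups of \cite{BMZ97}, V.~Bergelson and R.~McCutcheon \cite{BM98} proved the following.

\smallskip
\noindent
\textbf{Bergelson--McCutcheon's Theorem.}
\emph{Let $G$ be a countable amenable group in which the elements with finitely many conjugates form a subgroup of infinite index. Then every finite coloring of $G$ contains a monochromatic set $\{x,y,xy,yx\}$ with $xy\ne yx$.}

\smallskip
In 2007, the same authors \cite{BM07} extended the underlying recurrence theorem to measure preserving actions of arbitrary countable groups. This does not extend the coloring theorem, because a coloring of a non-amenable group need not give rise to an invariant measure.

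In 2014, V.~Bergelson and T.~Tao \cite{BT14} determined the distribution of the quadruple $(x,y,xy,yx)$ in finite quasirandom groups.

In 2024, M.~Bowen \cite{Bo24} gave a combinatorial proof of the theorem for amenable groups, together with extensions to more variables.

All these combinatorial results depend on an invariant mean. They give no information about a free group, whose amenable subgroups are cyclic. To the best of our knowledge, it has remained open whether amenability can be dropped, even for the free group on two generators. In this paper we settle the question for all groups.

\smallskip
\noindent
\textbf{Main Theorem.}
\emph{For a group $G$, the following are equivalent:
\begin{itemize}
\item Every finite coloring of $G$ contains a monochromatic set $\{x,y,xy,yx\}$ with $xy\ne yx$.
\item No subgroup of finite index in $G$ has a finite commutator subgroup.
\end{itemize}
Moreover, the first property holds in the free semigroup on two letters.}

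\smallskip
The plan of the proof has a parallel in the work of M.~Di Nasso and L.~Luperi Baglini \cite{DLB} on nonlinear Diophantine equations. In their Theorem 2.5, a recurrence theorem for sets of positive density supplies some of the unknowns. The other unknowns play the role of times of recurrence, and they are found in the same set because that set is also large in a second sense.\footnote{~For Schur's equation, a similar division of labor is found in \cite{Be86}.} In their Lemma 2.1, solutions of several equations are glued along a shared variable. Here $y,xy,yx$ come from recurrence, $x$ is the time, and we glue along $x$ one recurrence problem for each large color.

Two new tools are needed to carry out this plan. In place of an invariant density we use the density along a random walk. This is only stationary, but it has the symmetry we need: if $x$ and $y$ are independent pieces of the walk, then $xy$ and $yx$ have the same law. Section \ref{Recurrence} contains a recurrence theorem for this setting, with a bound that does not depend on the walk. In Section \ref{Sufficient} we use that uniformity to pass to a second walk, along which almost every time $x$ has a large color. The converse implication is proved in Section \ref{Necessary}.

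\section{Preliminary definitions and results}

\subsection{Partition regularity}

\begin{defn}
{\rm A \emph{Schur quadruple} in a semigroup is a set $\{x,y,xy,yx\}$ with $xy\ne yx$. We say that Schur quadruples are \emph{partition regular} (PR) on the semigroup if each of its finite colorings contains a monochromatic one.}
\end{defn}

\subsection{Random walks and density}

Let $M$ be a countable monoid with identity $1$, and let $\nu$ be a probability measure on $M$. We denote by $\nu^n$ the $n$-th convolution power, with $\nu^0$ the point mass at $1$, and we put
$$\bnu_N=\frac1N\sum_{n=1}^N\nu^n .$$
The notation $x\sim\lambda$ means that $x$ is a random element with law $\lambda$. Random elements that are introduced separately are independent. In the total variation norm,
\begin{equation}\label{almost}
\|\nu^k*\bnu_N*\nu^l-\bnu_N\|\le 2(k+l)/N .
\end{equation}

We fix once and for all a non-principal ultrafilter $\W$ on $\N$.

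\begin{defn}
{\rm The \emph{density} of a set $E\subseteq M$ is $d(E)=\lim_{N\to\W}\bnu_N(E)$.}
\end{defn}

The density is a finitely additive probability. For uniformly bounded quantities, limits along $\W$ commute with expectations over a countable probability space, and we will use this without mention. For instance, (\ref{almost}) gives
\begin{equation}\label{dstat}
d(E)=\E\,d(\{g\mid ag\in E\})=\E\,d(\{g\mid ga\in E\}),\qquad a\sim\nu .
\end{equation}

\subsection{Stationary systems}

The following is a two-sided version of the notion studied by H.~Furstenberg and E.~Glasner \cite{FG10}.

\begin{defn}
{\rm A $\nu$-\emph{stationary system} is a compact metrizable space $X$ with a left action and a right action of $M$, which are continuous and commute with each other, together with a Borel probability $\mu$ such that $ay$ and $ya$ have law $\mu$ when $a\sim\nu$ and $y\sim\mu$.

An \emph{extension} of $(X,\mu)$ is a $\nu$-stationary system $(\tilde X,\tilde\mu)$ with a continuous map $\pi:\tilde X\to X$ that respects both actions and sends $\tilde\mu$ to $\mu$.}
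\end{defn}

If $Y$ is compact metrizable, then $M$ acts on both sides of $Y^{M\times M}$ by
\begin{equation}\label{shift}
(a\varphi)(s,t)=\varphi(sa,t),\qquad (\varphi a)(s,t)=\varphi(s,at).
\end{equation}

Given a stationary system, let $a\sim\nu$ and $y\sim\mu$. We consider the following $\sigma$-algebras of Borel sets $B\subseteq X$:
\begin{itemize}
\item $B\in\cL$ if $1_B(ay)=1_B(y)$ almost surely;
\item $B\in\cR$ if $1_B(ya)=1_B(y)$ almost surely;
\item $B\in\cC$ if $1_B(ay)=1_B(ya)$ almost surely;
\item $\cI=\cL\cap\cR$.
\end{itemize}
The operators $Pf(y)=\E_a f(ay)$ and $Qf(y)=\E_a f(ya)$ are commuting contractions of $L^2(\mu)$. All functions are real valued. We will use the following facts.

\begin{enumerate}
\item[(S1)] The averages $\frac1N\sum_{n=1}^NP^nf$ and $\frac1N\sum_{n=1}^NQ^nf$ converge in $L^2(\mu)$ to $\E(f|\cL)$ and $\E(f|\cR)$, respectively.
\item[(S2)] Let $\alpha,\beta,\gamma$ be measurable for $\cL,\cR,\cC$, respectively. If $x\sim\nu^n$ and $y\sim\mu$, then almost surely $\alpha(xy)=\alpha(y)$, $\beta(yx)=\beta(y)$ and $\gamma(xy)=\gamma(yx)$.
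\item[(S3)] Call a probability $\mu$ \emph{$\eta$-stationary} if the laws of $ay$ and $ya$ are within $\eta$ of $\mu$ in total variation. Then weak$^*$ limits of $\eta$-stationary probabilities are $\eta$-stationary.
\end{enumerate}

Property (S1) is the mean ergodic theorem. Indeed, the identity $\E|f(ay)-f(y)|^2=2\langle f-Pf,f\rangle$ shows that the fixed vectors of $P$ are the $\cL$-measurable functions, and similarly for $Q$. For (S2), write $x=a_1\cdots a_n$ and treat one letter at a time. For instance, the $i$-th step for $\gamma$ moves $a_i$ from the left to the right of the point $a_{i+1}\cdots a_n\,y\,a_1\cdots a_{i-1}$, which has law $\mu$ and is independent of $a_i$. Property (S3) holds because $P$ and $Q$ preserve continuous functions.

\subsection{Two classical theorems}

The first one is the triangle removal lemma.\footnote{~It is usually stated for uniform weights. To obtain the present form, replace each vertex by a positive number of copies nearly proportional to its weight, apply the usual lemma, and delete a pair when at least one third of its copies were deleted.}

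\begin{thm}[\cite{RS78}]\label{removal}
For every $\theta>0$ there exists $\tau>0$ with the following property. Consider a tripartite graph whose three parts are finite probability spaces, and assume that its triangles have product measure less than $\tau$. Then all triangles can be destroyed by deleting, between each two parts, a set of edges of product measure at most $\theta$.
\end{thm}

The second one is due to B.~H.~Neumann.

\begin{thm}[\cite{Ne54}]\label{BFC}
If the conjugacy classes of a group have bounded finite size, then its commutator subgroup is finite.
\end{thm}

\section{Recurrence in stationary systems}\label{Recurrence}

For bounded Borel functions $f_0,f_1,f_2$ on a $\nu$-stationary system, put
$$\Lambda_N(f_0,f_1,f_2)=\E\,f_0(y)f_1(xy)f_2(yx),\qquad x\sim\bnu_N,\ y\sim\mu .$$
Our goal is a lower bound for $\Lambda_N(1_A,1_A,1_A)$. The method is modeled on the use of extensions by T.~Austin \cite{Au10} and B.~Host \cite{Ho09} for commuting measure preserving transformations, and on the deduction of the corners theorem from triangle removal by J.~Solymosi \cite{So03}.

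Let us start with the functions for which the limit can be computed.

\begin{lem}\label{structured}
Let $\alpha,\alpha'$ be $\cL$-measurable, let $\beta,\beta'$ be $\cR$-measurable, and let $\gamma,\gamma'$ be $\cC$-measurable bounded functions. Then:
\begin{enumerate}
\item Any two of $\cL,\cR,\cC$ are conditionally independent over $\cI$.
\item $\lim_N\Lambda_N(\alpha\beta,\alpha'\gamma,\beta'\gamma')=\int\E(\alpha\alpha'|\cI)\,\E(\beta\beta'|\cI)\,\E(\gamma\gamma'|\cI)\,d\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
(1). Since $P$ and $Q$ commute, so do the projections $\E(\cdot|\cL)$ and $\E(\cdot|\cR)$, by (S1). Their product is therefore $\E(\cdot|\cI)$, and so $\E(\beta|\cL)=\E(\beta|\cI)$. By (S2) we have $P^n\gamma=Q^n\gamma$ for all $n$. Hence $\E(\gamma|\cL)=\E(\gamma|\cR)$, and this function equals $\E(\gamma|\cI)$. These identities are the required independences.

(2). By (S2), the average equals $\E\,(\alpha\alpha'\beta\beta')(y)\,(\gamma\gamma')(xy)$. By (S1), it converges to $\int\alpha\alpha'\beta\beta'\,\E(\gamma\gamma'|\cL)\,d\mu$. Now apply (1).
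\end{proof}

Next we show that, after passing to an extension, nothing else contributes. We use the $\sigma$-algebras
$$\cB_0=\cL\vee\cR,\qquad\cB_1=\cL\vee\cC,\qquad\cB_2=\cR\vee\cC,$$
and we mark with a tilde those of an extension.

\begin{lem}\label{control}
Let $|f_0|,|f_1|,|f_2|\le1$, and let $b=\limsup_N|\Lambda_N(f_0,f_1,f_2)|$. For each $i\in\{0,1,2\}$ there is an extension such that
$$b^4\le\|\E(f_i\circ\pi\,|\,\tilde\cB_i)\|_2 .$$
\end{lem}

\begin{proof}
Exchanging left and right swaps the cases $i=1$ and $i=2$, so it is enough to treat $i=0$ and $i=2$.

Fix $K\in\N$. Given $N$, take $a_1,\ldots,a_{N+K}\sim\nu$ and $y_*\sim\mu$, and for $m\le N+K$ put
$$x_m=a_1\cdots a_m,\qquad y_m=a_{m+1}\cdots a_{N+K}\,y_*,\qquad \xi_m=f_0(y_m)f_2(y_mx_m).$$
The pair $(x_m,y_m)$ has law $\nu^m\otimes\mu$, and the point $w=x_my_m$ does not depend on $m$. Thus
$$\Lambda_N(f_0,f_1,f_2)=\frac1N\sum_{m=1}^N\E\Big[f_1(w)\,\frac1K\sum_{k=1}^K\xi_{m+k}\Big]+O(K/N),$$
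and the Cauchy--Schwarz inequality gives
\begin{equation}\label{vdc}
b^2\le\limsup_N\frac1{K^2}\sum_{k,k'=1}^K\frac1N\sum_{m=1}^N\E\,\xi_{m+k}\,\xi_{m+k'} .
\end{equation}

Assume that $k\le k'$. Write $x=x_{m+k}$, $z=a_{m+k+1}\cdots a_{m+k'}$ and $y=y_{m+k'}$. These are independent, with laws $\nu^{m+k}$, $\nu^{k'-k}$ and $\mu$, and
$$\xi_{m+k}\,\xi_{m+k'}=f_0(zy)f_2(zyx)\cdot f_0(y)f_2(yxz)=\Phi_z(y)\,\Psi_z(yx),$$
where
$$\Phi_z(y)=f_0(y)f_0(zy),\qquad\Psi_z(y)=f_2(zy)f_2(yz).$$
So $\E\,\xi_{m+k}\xi_{m+k'}=\E_z\langle\Phi_z,Q^{m+k}\Psi_z\rangle$. Let $\rho_K=K^{-2}\sum_{k,k'=1}^K\nu^{|k-k'|}$, and from now on let $z\sim\rho_K$. By (\ref{vdc}), (S1) and dominated convergence,
$$b^2\le\E_z\,\langle\E(\Phi_z|\cR),\E(\Psi_z|\cR)\rangle .$$
Both functions in the inner product have norm at most $1$. It follows that $b^4$ is at most each of $\E_z\|\E(\Phi_z|\cR)\|_2^2$ and $\E_z\|\E(\Psi_z|\cR)\|_2^2$. By (S1) again, if $L=L(K)\ge K$ is large enough and $v\sim\bnu_L$, then
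\begin{equation}\label{cubes}
\begin{aligned}
b^4-1/K&\le\E\,f_0(zyv)\,f_0(zy)\,f_0(y)\,f_0(yv),\\
b^4-1/K&\le\E\,f_2(zyv)\,f_2(zy)\,f_2(yz)\,f_2(yvz).
\end{aligned}
\end{equation}

We now build the extension. Let $\tilde X=X\times(X^5)^{M\times M}$, where $M$ acts on the first factor by the given actions and on the second factor by (\ref{shift}). Let $\pi$ be the first projection. Define $\Theta(z,y,v)=(zyv,\varphi)\in\tilde X$, where
$$\varphi(s,t)=(\,szy,\ \ ysz,\ \ y,\ \ yvt,\ \ yvtsz\,).$$
Then $a\,\Theta(z,y,v)=\Theta(az,y,v)$ and $\Theta(z,y,v)\,a=\Theta(z,y,va)$. Since $\|\nu*\rho_K-\rho_K\|\le4/K$, the law $\tilde\mu_K$ of $\Theta(z,y,v)$ is $4/K$-stationary. By (S3), a weak$^*$ limit point $\tilde\mu$ of these laws is stationary.

Let $w_1,\ldots,w_5:\tilde X\to X$ be the five components of $\varphi(1,1)$. At $\Theta(z,y,v)$ they take the values $zy$, $yz$, $y$, $yv$ and $yvz$. So $\pi$ and all the $w_l$ have law $\mu$ under every $\tilde\mu_K$, and hence under $\tilde\mu$. In particular, $(\tilde X,\tilde\mu)$ is an extension. Moreover, by approximating $f_0$ and $f_2$ in $L^1(\mu)$ with continuous functions, we can pass to the limit in (\ref{cubes}):
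\begin{equation}\label{limitcubes}
\begin{aligned}
b^4&\le\int f_0(\pi)\,f_0(w_1)\,f_0(w_3)\,f_0(w_4)\,d\tilde\mu,\\
b^4&\le\int f_2(\pi)\,f_2(w_1)\,f_2(w_2)\,f_2(w_5)\,d\tilde\mu .
\end{aligned}
\end{equation}

For every $a\in M$ and every point $\omega=\Theta(z,y,v)$ one has
$$w_l(\omega a)=w_l(\omega)\ \ (l=1,2,3),\qquad w_4(a\omega)=w_4(\omega),\qquad w_5(a\omega)=w_5(\omega a),$$
where both sides of the last identity equal $yvaz$. These are closed conditions on $\omega$, so they hold on the support of $\tilde\mu$. Therefore $w_1,w_2,w_3$ are $\tilde\cR$-measurable, $w_4$ is $\tilde\cL$-measurable, and $w_5$ is $\tilde\cC$-measurable. In the two lines of (\ref{limitcubes}), the product of the last three factors is thus measurable for $\tilde\cB_0$ and $\tilde\cB_2$, respectively. As this product is bounded by $1$, the lemma follows.
\end{proof}

We can now prove the recurrence theorem. It will be essential that $\delta$ does not depend on $\nu$.

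\begin{thm}\label{roth}
For every $\varepsilon>0$ there exists $\delta>0$ with the following property. If $\nu$ is a probability on a countable monoid, $(X,\mu)$ is a $\nu$-stationary system, and $A\subseteq X$ is a Borel set with $\mu(A)\ge\varepsilon$, then
$$\liminf_{N\to\infty}\Lambda_N(1_A,1_A,1_A)\ge\delta .$$
\end{thm}

\begin{proof}
Let $\theta=\varepsilon/12$, let $\tau$ be given by Theorem \ref{removal}, and put $\delta=\theta^3\tau\varepsilon/2$. Fix any $\eta>0$.

Passing to an extension, and replacing $A$ by its preimage, does not change $\mu(A)$ or $\Lambda_N(1_A,1_A,1_A)$. It does not decrease any term of the energy
$$\sum_{i=0}^2\|\E(1_A|\cB_i)\|_2^2\le3,$$
because $\pi^{-1}\cB_i\subseteq\tilde\cB_i$. So we may assume that no further extension increases the energy by more than $\eta^2$. Choose finite partitions $\cP_1\subseteq\cL$, $\cP_2\subseteq\cR$ and $\cP_3\subseteq\cC$ such that the functions
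$$F_0=\E(1_A|\cP_1\vee\cP_2),\qquad F_1=\E(1_A|\cP_1\vee\cP_3),\qquad F_2=\E(1_A|\cP_2\vee\cP_3)$$
satisfy $\|F_i-\E(1_A|\cB_i)\|_2\le\eta$. We give them the value $0$ on cells of measure zero. By Pythagoras' theorem, in every extension one has
$$\|\E((1_A-F_i)\circ\pi\,|\,\tilde\cB_i)\|_2\le2\eta .$$
Replacing the three arguments one at a time, we obtain from Lemma \ref{control} that
\begin{equation}\label{replace}
\limsup_N|\Lambda_N(1_A,1_A,1_A)-\Lambda_N(F_0,F_1,F_2)|\le3(2\eta)^{1/4}.
\end{equation}

For $y\in X$, give each cell $U$ of the three partitions the weight $m_y(U)=\E(1_U|\cI)(y)$, with versions chosen so that every $\cP_l$ becomes a probability space. Regard each $F_i$ as a function of two cells. By Lemma \ref{structured}(2), $\Lambda_N(F_0,F_1,F_2)$ converges to
\begin{equation}\label{count}
\int\sum_{U_1,U_2,U_3}F_0(U_1,U_2)F_1(U_1,U_3)F_2(U_2,U_3)\prod_{l=1}^3m_y(U_l)\ d\mu(y),
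\end{equation}
where $U_l$ ranges over $\cP_l$.

Form the tripartite graph on $\cP_1,\cP_2,\cP_3$ in which two cells are adjacent when the corresponding $F_i$ is at least $\theta$. Let $Z\in\cI$ be the set of those $y$ for which the triangles have $m_y$-weight at least $\tau$. For $y\notin Z$, let $D_y$ be the first set of edges, in some fixed enumeration, that satisfies the conclusion of Theorem \ref{removal} for the weights $m_y$. The map $y\mapsto D_y$ is $\cI$-measurable.

If $y\in A\setminus Z$, then either $F_i(y)<\theta$ for some $i$, or else the three cells containing $y$ form a triangle, and one of its edges lies in $D_y$. The first alternative has measure at most $3\theta$, because
$$\mu(A\cap\{F_i<\theta\})=\int_{\{F_i<\theta\}}F_i\,d\mu\le\theta .$$
The second alternative also has measure at most $3\theta$. Indeed, by Lemma \ref{structured}(1), the conditional law over $\cI$ of any two of the cells containing $y$ is the product of the weights $m_y$. We conclude that $\mu(Z)\ge\varepsilon-6\theta=\varepsilon/2$.

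So (\ref{count}) is at least $\theta^3\tau\mu(Z)\ge\delta$. Since $\eta$ was arbitrary, the theorem follows from (\ref{replace}).
\end{proof}

\section{Sufficient conditions for PR}\label{Sufficient}

Theorem \ref{roth} produces $y$, $xy$ and $yx$, but it does not control the color of $x$. There is a real difficulty here. In a free semigroup, the colors that a word is likely to have may depend on how it begins and ends, and $x$ need not begin and end like $y$. The next lemma allows us to prescribe both ends of all the words at once, while remaining among the laws to which Theorem \ref{roth} applies.

\begin{lem}\label{localize}
Assume that $\nu$ has full support, and let $u_0,v_0\in M$. Then there exist a probability $\sigma$ on $M$ and a number $q>0$ such that
$$\lim_{N\to\infty}\ \sup_{E\subseteq M}\big|\,\bsi_{\lfloor qN\rfloor}(E)-\bnu_N(\{g\mid u_0gv_0\in E\})\,\big|=0 .$$
\end{lem}

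\begin{proof}
Let $z=v_0u_0$ and $q=\nu(z)/2$. We can generate independent steps $a_1,a_2,\ldots$ with law $\nu$ in such a way that each step, independently of the others, is \emph{marked} with probability $q$, and every marked step equals $z$. Let $n_1<n_2<\ldots$ be the marked times, and let $\sigma$ be the law of $u_0\,a_1\cdots a_{n_1-1}\,v_0$. The stretches between consecutive marks are independent and identically distributed, and each marked step equals $v_0u_0$. Hence $u_0\,a_1\cdots a_{n_t-1}\,v_0$ has law $\sigma^t$.

Given $E$, let $\chi_n$ be the indicator of the event ``$n$ is marked and $u_0a_1\cdots a_{n-1}v_0\in E$'', and put $T=\lfloor qN\rfloor$. Then
$$\E\sum_{n\le n_T}\chi_n=\sum_{t=1}^T\sigma^t(E),\qquad
\E\sum_{n\le N}\chi_n=q\sum_{n=0}^{N-1}\nu^n(\{g\mid u_0gv_0\in E\}).$$
The two random sums differ by at most $|S-T|$, where $S$ is the number of marks up to time $N$. Since $S$ is binomial with mean $qN$, we have $\E|S-T|\le\sqrt N+1$. Dividing by $T$ completes the proof.
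\end{proof}

We also need a condition which makes commuting pairs negligible.

\begin{defn}
{\rm For $x\in M$, put
$$\kappa(x)=\sup_{u,v\in M}d(\{g\mid ugv\ \text{commutes with}\ x\}).$$
We say that $\nu$ is \emph{noncommutative} if it has full support and
$$d(\{g\mid\kappa(ugv)>t\})=0\qquad\text{for all}\ u,v\in M\ \text{and}\ t>0 .$$}
\end{defn}

Here is our general sufficient condition.

\begin{thm}\label{monoid}
If the countable monoid $M$ carries a noncommutative probability $\nu$, then in every finite coloring of $M$ some color class of positive density contains a Schur quadruple.
\end{thm}

\begin{proof}
Let $c:M\to\{1,\ldots,r\}$ be the coloring. We divide the proof into four steps.

\smallskip
1. \emph{The large colors.} For $u,v\in M$, let $p(u,v)\in\R^r$ be the probability vector with entries
$$p_j(u,v)=d(\{g\mid c(ugv)=j\}).$$
In the closure of the set of these vectors, pick a point $p^*$ whose Euclidean norm $|p^*|$ is maximal. Put
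$$J=\{j\mid p_j^*>0\},\qquad\theta=\min_{j\in J}p_j^*,\qquad\varepsilon=\tfrac12(\theta/2)^r,$$
and let $\delta$ be given by Theorem \ref{roth} for this $\varepsilon$. Take $\eta>0$ with $\eta\le\theta^2/64$ and $r\eta<\delta/8$. Then choose $u_0,v_0\in M$ with $|p(u_0,v_0)-p^*|\le\eta$, and let $\sigma$ and $q$ be given by Lemma \ref{localize}.

\smallskip
2. \emph{The large colors persist along $\sigma$.} By Lemma \ref{localize}, for all $u,v\in M$,
$$p_j(uu_0,v_0v)=\lim_{N\to\W}\bsi_{\lfloor qN\rfloor}(\{g\mid c(ugv)=j\}).$$
Now let $L\in\N$ and $u,v\sim\bsi_L$. Averaging this identity and applying (\ref{almost}) to $\sigma$, we get $\E\,p(uu_0,v_0v)=p(u_0,v_0)$. By the maximality of $|p^*|$,
$$\E\,|p(uu_0,v_0v)-p(u_0,v_0)|^2\le|p^*|^2-|p(u_0,v_0)|^2\le2\eta .$$
By Chebyshev's inequality, with probability at least $1/2$ the two vectors on the left are within $\theta/4$ of each other. In that case $p_j(uu_0,v_0v)\ge\theta/2$ for all $j\in J$. Hence, for every $L$,
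\begin{equation}\label{large}
\E\prod_{j\in J}p_j(uu_0,v_0v)\ge\varepsilon .
\end{equation}

\smallskip
3. \emph{One system for all large colors.} Given $L,N\in\N$, let $u,v\sim\bsi_L$, let $g_j\sim\bnu_N$ for $j\in J$, and put
$$y_j=u\,u_0\,g_j\,v_0\,v .$$
Let $X=(\{1,\ldots,r\}^J)^{M\times M}$, with the actions (\ref{shift}), and let $\mu_{L,N}$ be the law of the point
$$\varphi(s,t)=\big(c(sy_jt)\big)_{j\in J}.$$
Passing from $\varphi$ to $a\varphi$ replaces $u$ by $au$, and passing to $\varphi a$ replaces $v$ by $va$. So $\mu_{L,N}$ is $2/L$-stationary with respect to $\sigma$. By (S3), the weak$^*$ limit
$$\mu=\lim_{L\to\W}\ \lim_{N\to\W}\mu_{L,N}$$
makes $X$ a $\sigma$-stationary system. The set $A=\{\varphi\mid\varphi(1,1)=(j)_{j\in J}\}$ is clopen. Since the $g_j$ are independent, (\ref{large}) shows that $\mu(A)\ge\varepsilon$.

\smallskip
4. \emph{The shared variable.} Let $x\sim\bsi_T$, where $T=\lfloor qN'\rfloor$. As $N'\to\W$, Lemma \ref{localize} shows that
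$$\Prob(c(x)\notin J)\to\sum_{j\notin J}p_j(u_0,v_0)\le r\eta ,$$
and also that $\E\,\kappa(x)\to0$, because $\nu$ is noncommutative. By Theorem \ref{roth}, applied to $\sigma$, we can therefore fix $T$ such that
$$\Prob(c(x)\notin J)<\frac\delta8,\qquad\E\,\kappa(x)<\frac\delta{8r},\qquad
\int\E_x\,1_A(\varphi)1_A(x\varphi)1_A(\varphi x)\,d\mu(\varphi)>\frac\delta2 .$$
The last integrand is a continuous function of $\varphi$. So there is $L$ such that, for $\W$-almost all $N$, the following holds with probability greater than $\delta/2$:
\begin{equation}\label{allcolors}
c(y_j)=c(xy_j)=c(y_jx)=j\qquad\text{for all}\ j\in J .
\end{equation}
For this $L$ and every $j\in J$, conditioning on $x,u,v$ gives
$$\lim_{N\to\W}\Prob(xy_j=y_jx)\le\E\,\kappa(x)<\frac\delta{8r}.$$
Thus, for a suitable $N$, with probability greater than $\delta/4$ the event (\ref{allcolors}) occurs, $c(x)\in J$, and $x$ commutes with none of the $y_j$. For $j=c(x)$, the set $\{x,y_j,xy_j,y_jx\}$ is then a Schur quadruple of color $j$.

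Finally, by (\ref{dstat}), that color class has density at least $\nu(u_0)\nu(v_0)\,p_j(u_0,v_0)$, which is positive.
\end{proof}

As in \cite{DLB}, the conclusion can be expressed by a single ultrafilter.

\begin{cor}
Under the hypothesis of Theorem \ref{monoid}, there is an ultrafilter $\U$ on $M$ such that every $A\in\U$ has positive density and contains a Schur quadruple.
\end{cor}

\begin{proof}
Consider the sets that have density zero or contain no Schur quadruple. This family is closed under subsets, so by Theorem \ref{monoid} finitely many of its members never cover $M$. Take an ultrafilter containing all their complements.
\end{proof}

It remains to find noncommutative probabilities. Let us begin with words.

\begin{thm}\label{words}
Schur quadruples are PR on the free semigroup on two letters.
\end{thm}

\begin{proof}
Let $M$ be the free monoid on the letters $\mathsf a,\mathsf b$, and let $\nu$ be a probability with full support such that $\nu(\mathsf a)=\nu(\mathsf b)$.

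We claim that $d(E)=0$ whenever $E$ contains at most one word of each length. In a walk of $n$ steps, condition on the set of times at which the step is a single letter, and on the values of all other steps. If there are $k$ such times, then the product is uniformly distributed over $2^k$ words of the same length. Hence $\nu^n(E)\le\E\,2^{-k}=(1-\nu(\mathsf a))^n$, and the claim follows.

Two commuting words of the same length are equal. If $x\ne1$ commutes with $y$ and with $y'$, then $y$ and $y'$ are both prefixes of $xxx\cdots$, so at most one word of each length commutes with $x$. By the claim, $\kappa(x)=0$ for all $x\ne1$. Also $d(\{g\mid ugv=1\})=0$ for all $u,v$. Thus $\nu$ is noncommutative.

Given a coloring of the free semigroup, we give the empty word any color and apply Theorem \ref{monoid}. The empty word commutes with everything, so it does not occur in the resulting quadruple.
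\end{proof}

We now turn to groups. The argument below is close to known ones on commuting probability (see \cite{To20}), and it includes the short proof that bounded bi-harmonic functions are constant (see \cite{Ka92}).

\begin{thm}\label{groups}
If no subgroup of finite index in the group $G$ has a finite commutator subgroup, then Schur quadruples are PR on $G$.
\end{thm}

\begin{proof}
Let $B_m$ be the set of elements with at most $m$ conjugates. It is closed under inversion and conjugation, and $B_mB_{m'}\subseteq B_{mm'}$. We first prove:
\begin{itemize}
\item[$(*)$] For all $m,k\in\N$ there exist $s_1,\ldots,s_k\in G$ such that $s_is_j^{-1}\notin B_m$ for $i\ne j$.
\end{itemize}
If $(*)$ fails, a maximal family of this kind is a finite set $F$ with $G=B_mF$. Then the subgroup $H=\bigcup_nB_n$ has finite index, and $H=B_m(F\cap H)$. So the conjugacy classes of $H$ have bounded size, and by Theorem \ref{BFC} its commutator subgroup is finite. This contradicts the hypothesis.

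Each instance of $(*)$ is witnessed by finitely many elements, namely the $s_i$ together with elements that conjugate each $s_is_j^{-1}$ in $m+1$ different ways. So some countable subgroup satisfies $(*)$ as well, and we may assume that $G$ is countable. Let $\nu$ be any probability on $G$ with full support. By Theorem \ref{monoid}, it suffices to show that $\nu$ is noncommutative.

Let $H$ be any subgroup. The densities of its left cosets have sum at most $1$, so one of them is maximal. By (\ref{dstat}), all of them are then equal, and hence they are at most $1/[G:H]$. Now $\{g\mid ugv\ \text{commutes with}\ x\}$ is a left coset of a conjugate of the centralizer of $x$. It follows that $\kappa(x)\le1/m$ whenever $x\notin B_m$. Since $ugv$ is conjugate to $vug$, we only have to show that, for each $m$, the function
$$h(s)=d(\{g\mid sg\in B_m\})=d(s^{-1}B_m)$$
vanishes identically.

Let $a\sim\nu$. By (\ref{dstat}), $\E\,h(sa)=h(s)$. Since $asg$ is conjugate to $sga$, (\ref{dstat}) also gives $\E\,h(as)=h(s)$. Let $g_n\sim\nu^n$ and $e_n=\E\,h(g_n)^2$. By the second identity,
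$$\E\,|h(ag_n)-h(g_n)|^2=e_{n+1}-e_n .$$
So the bounded sequence $(e_n)$ is nondecreasing, and $e_{n+1}-e_n\to0$. By the first identity, for every $s\in G$,
$$|h(s)-h(1)|^2=\big|\E\,[h(sg_n)-h(g_n)]\big|^2\le\frac{e_{n+1}-e_n}{\nu(s)}\longrightarrow0 .$$
Thus $h$ is constant. Finally, apply $(*)$ with $m^2$ in place of $m$. The sets $s_i^{-1}B_m$ for $i=1,\ldots,k$ are pairwise disjoint, so $h\le1/k$. As $k$ is arbitrary, $h=0$.
\end{proof}

\begin{ex}
{\rm Schur quadruples are PR on every nonabelian free group, and on every group that contains a free semigroup on two generators. By Theorem \ref{words}, in these cases it is enough to color the positive words.}
\end{ex}

\begin{ex}
{\rm Schur quadruples are PR on every infinite simple group. This includes the Tarski monsters, whose proper subgroups are all cyclic of finite order.}
\end{ex}

\section{Necessary conditions for PR}\label{Necessary}

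The hypothesis of Theorem \ref{groups} cannot be weakened.

\begin{prop}\label{converse}
If $G$ has a subgroup $H$ of finite index whose commutator subgroup $H'$ is finite, then Schur quadruples are not PR on $G$.
\end{prop}

\begin{proof}
Replacing $H$ by the intersection of its conjugates, we may assume that $H$ is normal. Choose a representative in each left coset of $H'$, and write every $g\in G$ as the representative of $gH'$ times an element $\vartheta(g)\in H'$. Give $g$ the color $(gH,\vartheta(g))$. There are finitely many colors.

Assume that $x,y,xy,yx$ have the same color. From $xH=yH=xyH$ we get $x,y\in H$. Then $xy$ and $yx$ lie in the same coset of $H'$, and $\vartheta(xy)=\vartheta(yx)$. Hence $xy=yx$.
\end{proof}

Theorems \ref{words} and \ref{groups} and Proposition \ref{converse} together prove the Main Theorem. For finitely generated groups, the criterion takes a simpler form.

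\begin{cor}
Schur quadruples are PR on a finitely generated group if and only if the group is not virtually abelian.
\end{cor}

\begin{proof}
A subgroup $H$ of finite index is finitely generated. If $H'$ is finite, then each generator of $H$ has finitely many conjugates in $H$, and so the center of $H$ has finite index. Thus such a subgroup exists exactly when the group is virtually abelian.
\end{proof}

\begin{ex}
{\rm Finite generation is needed in the corollary. An infinite extraspecial $2$-group is not virtually abelian, but its commutator subgroup has order $2$. So two colors suffice to avoid Schur quadruples in it.}
\end{ex}

\section{Final remarks and open questions}

We close with three directions that our results leave open.

The first concerns more variables. Iterating Theorem \ref{roth} yields sets of recurrence that depend on the times already chosen, and we do not see how to keep the later times inside them.

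\bigskip
\noindent
\textbf{Open Problem 1.}
\emph{Given $k\ge3$ and a finite coloring of the free semigroup on two letters, must there be pairwise noncommuting $x_1,\ldots,x_k$ such that all products of distinct $x_i$, taken in any order, have the same color?}

\bigskip
The second concerns semigroups. Theorem \ref{monoid} applies to arbitrary countable monoids, but our necessary condition uses the group structure.

\bigskip
\noindent
\textbf{Open Problem 2.}
\emph{On which cancellative semigroups are Schur quadruples PR?}

\bigskip
The third concerns bounds. By compactness, Theorem \ref{words} gives for every $r$ a least $n(r)$ such that every $r$-coloring of the binary words of length at most $n(r)$ contains a monochromatic Schur quadruple. Our proof uses triangle removal and several passages to the limit, and it provides no explicit estimate.

\bigskip
\noindent
\textbf{Open Problem 3.}
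\emph{How fast does $n(r)$ grow?}

\end{document}
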